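\documentclass[11pt,a4paper]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\G}{\mathcal G}
\renewcommand{\H}{\mathcal H}
\newcommand{\Ge}{\widehat{\mathcal G}}
\newcommand{\Gt}{\widetilde{\mathcal G}}
\newcommand{\Xt}{\widetilde X}
\newcommand{\Csr}{C^*_{\mathrm r}}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}

\title{The Intersection Property of a Groupoid\\ without Small Subgroups}
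\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a second countable locally compact Hausdorff groupoid with a Haar system and without small subgroups has the residual intersection property if and only if its isotropy contains no recurrent amenable subgroup. It has the intersection property if and only if a generic isotropy group is discrete and $C^*$-simple. This carries a criterion of Borys from \'etale groupoids to a class containing Lie groupoids and actions of Lie groups, and proves its converse. In particular, a minimal action of a Lie group has a simple reduced crossed product exactly if some stabiliser is discrete and $C^*$-simple. The criterion fails if small subgroups are allowed, and without a countability assumption it fails even for minimal \'etale groupoids.
\end{abstract}

\section{Introduction}

Through the work of Kalantar--Kennedy \cite{KK}, Breuillard--Kalantar--Kennedy--Ozawa \cite{BKKO} and Kennedy \cite{Ken}, a discrete group is known to be $C^*$-simple precisely when each of its amenable subgroups has conjugates converging to the trivial subgroup. Kawabe \cite{Kaw} extended this to actions on compact spaces. For a Hausdorff \'etale groupoid with compact unit space and no fixed points, Borys \cite[Theorem~6.5]{Bor} stated that the absence of recurrent amenable subgroups in the isotropy implies the intersection property, and he asked whether it is equivalent to the residual intersection property. Kennedy, Kim, Li, Raum and Ursu \cite{KKLRU} located a gap in his argument and gave a necessary and sufficient condition of the same type for topologically transitive \'etale groupoids. Recently, Bray--Kennedy \cite{BK} and Boldrini \cite{Bol} showed that simplicity amounts to $C^*$-simplicity of a generic isotropy group, for minimal actions of countable groups on compact spaces and for second countable minimal Hausdorff \'etale groupoids with compact unit space, respectively.

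All of these results concern \'etale groupoids. Outside that class, the general criterion for simplicity of the reduced algebra that we are aware of is Renault's \cite{Ren91}, which requires a unit with discretely trivial isotropy. Our aim is to replace the \'etale condition by the absence of small subgroups. This also admits Lie groupoids and actions of Lie groups on locally compact spaces, whose isotropy may have any dimension. For a second countable Hausdorff groupoid of this kind we prove that \emph{the residual intersection property is equivalent to the absence of recurrent amenable subgroups} (Theorem~\ref{thm:residual}), which answers Borys' question in this generality. We also prove that \emph{the intersection property holds exactly if a generic isotropy group is discrete and $C^*$-simple} (Theorem~\ref{thm:main}). Nothing is assumed about compactness of the unit space or about the orbits. For actions of Lie groups we obtain a complete description of simplicity of the reduced crossed product (Corollary~\ref{cor:lie}).

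The two hypotheses cannot simply be dropped. We give a minimal groupoid with small subgroups for which the criterion fails. We also construct a minimal Hausdorff \'etale groupoid over the Cantor set, not $\sigma$-compact, whose reduced $C^*$-algebra is not simple although \emph{every} isotropy group is $C^*$-simple. Thus \cite[Theorem~6.5]{Bor} is false in the generality in which it is stated, and so is the Hausdorff case of \cite[Theorem~A]{KKLRU} as stated in the arXiv version. Neither result is used below.

In Section~\ref{sec:reduction} we describe the groupoid near a unit with discrete isotropy by an \'etale one, and in Section~\ref{sec:etale} we extract recurrent subgroups from ideals in the \'etale case. Section~\ref{sec:boundary} attaches a canonical representation to each isotropy group by means of its Furstenberg boundary. Inducing these representations in Section~\ref{sec:induction} produces ideals, whether or not the isotropy is discrete. The main results follow in Section~\ref{sec:simplicity} and the two examples in Section~\ref{sec:examples}.

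\textbf{Remarks.} For \'etale groupoids our positive results are close to \cite{KKLRU,CN,BK,Bol}, and their novelty lies in the non-\'etale case. Lemma~\ref{lem:tempered} is due to Christensen--Neshveyev \cite[Theorem~5.1]{CN}, and the use of the boundary in Proposition~\ref{prop:etale} goes back to Haagerup \cite{Haa} and Kennedy \cite{Ken}. The idea of combining the stabilisers of the Furstenberg boundary with Baire category comes from \cite{BK,Bol}, and the use of analytic sets from \cite{Bol}. For a single group, the obstruction coming from the identity component is due to Raum \cite{Rau}.

\section{Preliminaries}\label{sec:prelim}

Our general references are \cite{Ren80,Wil}. Unless stated otherwise, $\G$ is a second countable locally compact Hausdorff groupoid with unit space $X$ and left Haar system $(\mu^x)_{x\in X}$. Its range and source maps $r,s$ are then open. We write $\G_x=s^{-1}(x)$ and $\G|_V=r^{-1}(V)\cap s^{-1}(V)$, and $\Gamma_x$ for the isotropy group at $x$. Let $\mu_x$ be the image of $\mu^x$ under inversion and $\pi_x$ the representation of $C_c(\G)$ on $L^2(\G_x,\mu_x)$ by left convolution. The completion of $C_c(\G)$ in the norm $\sup_x\|\pi_x(f)\|$ is $\Csr(\G)$, and $x\mapsto\|\pi_x(a)\|$ is lower semicontinuous for every $a\in\Csr(\G)$. Ideals are closed and two-sided.

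The algebra $C_0(X)$ acts on $\Csr(\G)$ by the multipliers $hf=(h\circ r)f$. For an ideal $J$, the functions $h$ with $h\Csr(\G)\subseteq J$ form the ideal $C_0(O_J)$ of an open invariant set $O_J\subseteq X$.

\begin{definition}
The groupoid $\G$ has the \emph{intersection property} if $O_J\neq\emptyset$ for every non-zero ideal $J$ of $\Csr(\G)$. It has the \emph{residual intersection property} if $\G|_F$ has the intersection property for every non-empty closed invariant set $F\subseteq X$.
\end{definition}

Equivalently, the intersection property says that a non-degenerate representation of $\Csr(\G)$ is faithful as soon as it is faithful on the multipliers $C_0(X)$. For \'etale groupoids $C_0(O_J)=J\cap C_0(X)$, so this is the usual notion. In general, $\Csr(\G)$ is simple if and only if $\G$ is minimal and has the intersection property.

Let $\Sub(\G)$ be the set of closed subgroups of the isotropy groups. Its Chabauty topology is generated by the conditions of meeting a given open set and of missing a given compact set. We need the following facts, for which see \cite[Section~1]{Ren91} and \cite{Wil}. The space $\Sub(\G)$ is second countable, locally compact and Hausdorff. The base point map $p\colon\Sub(\G)\to X$ is continuous and proper, and $\G$ acts continuously by conjugation. One can choose left Haar measures $\beta^\Lambda$ such that $\Lambda\mapsto\int a\,d\beta^\Lambda$ is continuous for all $a\in C_c(\G)$, and the modular function $\Delta_\Lambda(t)$ is jointly continuous in $\Lambda$ and $t\in\Lambda$.

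\begin{definition}[{\cite[Definition~6.4]{Bor}}]
A closed subgroup $\Lambda\le\Gamma_x$ is \emph{recurrent} if the trivial subgroup $\{x\}$ is not in the closure of $\{g\Lambda g^{-1}\mid g\in\G_x\}$.
\end{definition}

By Kennedy's theorem \cite[Theorem~1.1]{Ken}, a discrete group is $C^*$-simple if and only if it has no recurrent amenable subgroup. The trivial group counts as $C^*$-simple. Conjugating only by elements of $\Gamma_x$, we obtain:
\begin{equation}\label{eq:kennedy}
\text{if $\Gamma_x$ is discrete and $C^*$-simple, no amenable subgroup of $\Gamma_x$ is recurrent in $\G$.}
\end{equation}
If $\G$ is minimal, a non-empty closed invariant set $Y\subseteq\Sub(\G)$ has $p(Y)=X$, since $p$ is proper. If such a $Y$ contains one trivial subgroup, it contains them all, since $x\mapsto\{x\}$ is continuous.

\begin{definition}
The groupoid $\G$ has \emph{no small subgroups} if every unit has a neighbourhood in $\G$ that contains no non-trivial subgroup of any isotropy group.
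\end{definition}

This holds for \'etale groupoids and for transformation groupoids of Lie groups, and it passes to restrictions. It also holds for Lie groupoids. Indeed, take coordinates $(s(g),v(g))$ near a unit in which the units are given by $v=0$. Then $v(gh)=v(g)+v(h)+O(|v(g)|\,|v(h)|)$, so $|v(g^2)|\ge\frac32|v(g)|$ for small isotropy elements $g$. If $\G$ has no small subgroups, every $\Gamma_x$ is a Lie group, possibly discrete, by the solution of Hilbert's fifth problem \cite{MZ}.

For $\Gamma\in\Sub(\G)$ we give $C_c(\Gamma)$ the convolution defined by $\beta^\Gamma$ and the involution $b^*(t)=\overline{b(t^{-1})}$. A unitary representation $\sigma$ of $\Gamma$ then defines the $*$-representation
\[
\sigma[b]=\int_\Gamma b(t)\,\Delta_\Gamma(t)^{-1/2}\sigma_t\,d\beta^\Gamma(t).
\]
For $a\in C_c(\G)$ we abbreviate $\sigma[a|_\Gamma]$ to $\sigma[a]$. The regular and quasi-regular representations are denoted $\lambda_\Gamma$ and $\lambda_{\Gamma/\Lambda}$, and $\prec$ is weak containment. If $\sigma$ is a representation of $\Gamma_y$ on $H_\sigma$, the \emph{induced representation} $\Ind\sigma$ acts by left convolution on the Hausdorff completion of $C_c(\G_y)\odot H_\sigma$ for
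\begin{equation}\label{eq:induced}
\langle\xi\otimes v,\eta\otimes w\rangle=\langle\sigma[\eta^**\xi]v,w\rangle,
\qquad (\eta^**\xi)(t)=\int\overline{\eta(g)}\,\xi(gt)\,d\mu_y(g).
\end{equation}
It is a non-degenerate representation of the full $C^*$-algebra of $\G$. Induction preserves weak containment, and $\Ind\lambda_{\Gamma_y}\cong\pi_y$; see \cite{IW}.

A property holds for \emph{generic} points if it holds on a comeagre set. We will use the following form of the Kuratowski--Ulam theorem.

\begin{lemma}\label{lem:KU}
Let $\theta\colon V\to T$ be a continuous open surjection of second countable locally compact Hausdorff spaces. Preimages of comeagre sets are comeagre. If $M\subseteq V$ is comeagre, then $M\cap\theta^{-1}(t)$ is dense in $\theta^{-1}(t)$ for generic $t$.
\end{lemma}
\begin{proof}
Preimages of dense open sets are dense and open. For the second claim, let $M\supseteq\bigcap_nM_n$ with $M_n$ dense and open. For $O$ in a countable basis of $V$, the set $\theta(O)\setminus\theta(O\cap M_n)$ is nowhere dense. If $t$ avoids all these sets, each $M_n$ meets $\theta^{-1}(t)$ densely, and Baire's theorem applies to the fibre.
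\end{proof}

\section{Reduction to \'Etale Groupoids}\label{sec:reduction}

In this section $\G$ has no small subgroups. We first dispose of the units with non-discrete isotropy.

\begin{lemma}\label{lem:nondiscrete}
If $\Gamma_x$ is not discrete, it contains a recurrent abelian subgroup.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the closure of a non-trivial one-parameter subgroup of the Lie group $\Gamma_x$. Let $W$ be a compact neighbourhood of $x$ in $\G$ containing no non-trivial subgroup. A conjugate of $\Lambda$ based in the interior $W^\circ$ is connected and not contained in $W$, so it meets the compact set $W\setminus W^\circ$. Hence the subgroups that are based in $W^\circ$ and miss $W\setminus W^\circ$ form a neighbourhood of $\{x\}$ without conjugates of $\Lambda$.
\end{proof}

\begin{proposition}\label{prop:chart}
Suppose that $\Gamma_x$ is discrete. Then there are an open neighbourhood $V\subseteq X$ of $x$, a second countable Hausdorff \'etale groupoid $\Ge$ with unit space $T$, and a continuous open surjection $\theta\colon V\to T$ such that
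\begin{equation}\label{eq:blowup}
\G|_V\cong\{(y,\gamma,z)\in V\times\Ge\times V\mid\theta(y)=r(\gamma),\ \theta(z)=s(\gamma)\}.
\end{equation}
Moreover:
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $y\in V$, the group $\Gamma_y$ is isomorphic to the isotropy group of $\Ge$ at $\theta(y)$. A subgroup is recurrent in $\G$ if and only if its image is recurrent in $\Ge$.
\item If $\Ge$ has the intersection property, then so does $\G|_V$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a compact symmetric neighbourhood $W$ of $x$ that contains no non-trivial subgroup and satisfies $W^2\cap\Gamma_x=\{x\}$. The compact set $W^2\setminus W^\circ$ misses $\Gamma_x$, so it misses $\G|_V$ for a small open set $V$ with $x\in V\subseteq X\cap W^\circ$. Then
\[
\H=W^\circ\cap\G|_V=W\cap\G|_V=W^2\cap\G|_V
\]
is an open subgroupoid with unit space $V$. It is proper as $W$ is compact, and principal as its isotropy groups lie in $W$.

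It follows that $\H\times\H$ acts freely and properly on $\G|_V$ by left and right multiplication. The quotients $\Ge=\H\backslash\G|_V/\H$ and $T=V/\H$ are therefore second countable, locally compact and Hausdorff, with open quotient maps $g\mapsto[g]$ and $\theta$. If $\theta(y)=\theta(z)$, there is a unique $h(y,z)\in\H$ with range $y$ and source $z$, and by properness it depends continuously on $(y,z)$. So $[g][g']=[g\,h(s(g),r(g'))\,g']$ makes $\Ge$ a topological groupoid over $T$. Its range map is open and its unit space, the image of $\H$, is open. Hence $\Ge$ is \'etale. The map $g\mapsto(r(g),[g],s(g))$ is a continuous bijective homomorphism onto the right-hand side of \eqref{eq:blowup}. Its inverse is continuous because $g\mapsto[g]$ is open and $h(\cdot,\cdot)$ is continuous.

(a) By \eqref{eq:blowup}, a subgroup of $\Gamma_y$ has the form $\{y\}\times\Lambda\times\{y\}$. Its conjugates based in $V$ are the groups $\{z\}\times\gamma\Lambda\gamma^{-1}\times\{z\}$ with $\theta(z)=r(\gamma)$. A sequence of these tends to $\{y\}$ exactly if $z\to y$ and $\gamma\Lambda\gamma^{-1}\to\{\theta(y)\}$. As $\theta$ is open, every sequence tending to $\theta(y)$ lifts to one tending to $y$, and the claim follows.

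(b) By \eqref{eq:blowup} the groupoids $\G|_V$ and $\Ge$ are equivalent. By Sims--Williams \cite{SW}, their linking groupoid $\mathcal L$, whose unit space is $V\sqcup T$, has a Haar system for which $1_V$ and $1_T$ are full projections in the multiplier algebra of $\Csr(\mathcal L)$, with corners $\Csr(\G|_V)$ and $\Csr(\Ge)$. A non-zero ideal $J$ of the first corner equals $1_VI1_V$ for an ideal $I$ of $\Csr(\mathcal L)$, and $1_TI1_T\neq0$. By assumption $I$ contains a non-zero element of $C_0(T)$, so $O_I\ne\emptyset$. Being invariant, $O_I$ meets $V$, and $O_I\cap V\subseteq O_J$.
\end{proof}

We call such a set $V$ a \emph{chart}. The set $X_{\mathrm d}$ of units with discrete isotropy is invariant, and it is open because it is the union of the charts.

\begin{lemma}\label{lem:local}
If $X_{\mathrm d}$ is dense and $\G|_V$ has the intersection property for every chart $V$, then $\G$ has the intersection property.
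\end{lemma}
\begin{proof}
Let $J$ be an ideal and $0\neq a\in J$ positive. By lower semicontinuity, $\pi_y(a)\neq0$ for some $y\in X_{\mathrm d}$. Since $C_c(X_{\mathrm d})$ acts non-degenerately on $L^2(\G_y)$, a partition of unity yields a chart $V$ and a real function $h\in C_c(V)$ with $hah\neq0$. So $J$ has non-zero intersection with $B=\Csr(\G|_V)$, which is the closure of $C_0(V)\Csr(\G)C_0(V)$. Hence $kB\subseteq J$ for some non-zero real $k\in C_0(V)$. For $b\in\Csr(\G)$ we get $(k^2b)(k^2b)^*=k(kbb^*k)k\in J$, and thus $k^2b\in J$.
\end{proof}

\section{Recurrent Subgroups of \'Etale Groupoids}\label{sec:etale}

In this section $\G$ is a $\sigma$-compact Hausdorff \'etale groupoid, not necessarily second countable. A state $\varphi$ of $\Csr(\G)$ lies \emph{over} $x$ if it restricts to evaluation at $x$ on $C_0(X)$. Then $C_0(X)$ is in its multiplicative domain, and so
\[
\varphi(f)=\sum_{\gamma\in\Gamma_x}f(\gamma)\hat\varphi(\gamma)\qquad(f\in C_c(\G))
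\]
for a function $\hat\varphi$ on $\Gamma_x$ with $\hat\varphi(x)=1$. Let $g\in\G_x$, and let $u\in C_c(\G)$ be supported in an open bisection with $u(g)=1$. Then $g\varphi=\varphi(u^*\,\cdot\,u)$ is a state over $r(g)$, with associated function $\gamma\mapsto\hat\varphi(g^{-1}\gamma g)$.

The next lemma is a form of \cite[Theorem~5.1]{CN}. We include its short proof.

\begin{lemma}\label{lem:tempered}
For generic $x$ and every state $\varphi$ over $x$, the function $\hat\varphi$ defines a state of $\Csr(\Gamma_x)$.
\end{lemma}
\begin{proof}
Cover $\G$ by countably many open bisections. Fix $B_1,\dots,B_n$ among them and $c_1,\dots,c_n\in\mathbb Q+i\mathbb Q$. Let $F$ be the set of $x$ for which each $B_j$ contains an element $b_j(x)$ of $\Gamma_x$. It is locally closed, so $F\setminus F^\circ$ is nowhere dense. For $x\in F^\circ$ put $w_x=\sum_jc_j\lambda_{\Gamma_x}(b_j(x))$. Since $X$ is clopen in $\G$, any given relation among the $b_j(x)$ holds on a clopen subset of $F^\circ$. So the canonical trace $\operatorname{tr}((w_x^*w_x)^k)$ is locally constant, and $\|w_x\|=\sup_k\operatorname{tr}((w_x^*w_x)^k)^{1/2k}$ is lower semicontinuous. It is therefore continuous at generic points of $F^\circ$.

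Let $x$ be such a point and $\varepsilon>0$. Choose $h\in C_c(F^\circ)$ with $0\le h\le1=h(x)$, supported where $\|w_y\|<\|w_x\|+\varepsilon$. The function $f=\sum_jc_j(h\circ s)1_{B_j}$ is supported in the isotropy. In each regular representation it acts as a direct sum of operators $h(y)w_y$. Hence
\[
\Big|\sum_jc_j\hat\varphi(b_j(x))\Big|=|\varphi(f)|\le\|w_x\|+\varepsilon .
\]
There are only countably many choices of the $B_j$ and $c_j$. So for generic $x$ every $\hat\varphi$ defines a functional of norm at most one on $\Csr(\Gamma_x)$, and this functional is unital.
\end{proof}

\begin{proposition}\label{prop:etale}
If $\G$ does not have the intersection property, there is a non-empty open set $U\subseteq X$ such that $\Gamma_x$ contains a recurrent amenable subgroup for generic $x\in U$.
\end{proposition}
\begin{proof}
Let $J$ be a non-zero ideal with $J\cap C_0(X)=0$. For each $x$, the set $C_x$ of states over $x$ vanishing on $J$ is non-empty and weak$^*$ compact, and $gC_x=C_{r(g)}$ for $g\in\G_x$. Choose a positive $a\in J$ whose conditional expectation onto $C_0(X)$ has norm greater than $2$, and $f\in C_c(\G)$ with $\|a-f\|<1$. Then $U=\{x\in X\mid|f(x)|>1\}$ is open and non-empty, and $K=\supp f\setminus X$ is compact. For $x\in U$ and $\varphi\in C_x$ we have $|\varphi(f)|<1<|f(x)|$. Thus $\hat\varphi$ is non-zero somewhere on $K\cap\Gamma_x$.

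Let $x\in U$ be as in Lemma~\ref{lem:tempered} and let $Z$ be the Furstenberg boundary of $\Gamma_x$. Consider all states of $C(Z)\rtimes_{\mathrm r}\Gamma_x$ that extend one of the states $\hat\varphi$ with $\varphi\in C_x$. Their restrictions to $C(Z)$ form a non-empty closed invariant set of probability measures. By strong proximality it contains a point mass $\delta_z$. A state restricting to $\delta_z$ has $C(Z)$ in its multiplicative domain, so it vanishes on all group elements that move $z$. Hence some $\varphi\in C_x$ has $\hat\varphi$ supported in the stabiliser $\Lambda$ of $z$, which is amenable \cite{BKKO}.

If $g\in\G_x$ and $r(g)\in U$, the first paragraph applied to $g\varphi$ shows that $g\Lambda g^{-1}$ meets $K$. The subgroups based in $U$ and missing $K$ form a neighbourhood of $\{x\}$, so $\Lambda$ is recurrent.
\end{proof}

In particular, the conclusion of \cite[Theorem~6.5]{Bor} does hold for $\sigma$-compact groupoids. In the opposite direction we have the following.

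\begin{proposition}\label{prop:notrecurrent}
Suppose that a generic isotropy group of $\G$ is $C^*$-simple and that the orbit of $x$ is dense. Then no amenable subgroup $\Lambda\le\Gamma_x$ is recurrent.
\end{proposition}
\begin{proof}
Let $Y$ be the closure of the conjugacy class of $\Lambda$. As $p$ is proper, $p(Y)=X$. For $f\in C_c(\G)$, the sum $\varphi_{\Lambda'}(f)=\sum_{\gamma\in\Lambda'}f(\gamma)$ depends continuously on $\Lambda'\in\Sub(\G)$. For amenable $\Lambda'$ it satisfies $|\varphi_{\Lambda'}(f)|\le\|\lambda_{\Lambda'}(f|_{\Lambda'})\|\le\|f\|$. So every $\Lambda'\in Y$ defines a state over $p(\Lambda')$ whose associated function is the indicator function of $\Lambda'$. If $y=p(\Lambda')$ is generic, Lemma~\ref{lem:tempered} shows that the trivial character is bounded on $\Csr(\Lambda')$. Then $\Lambda'$ is amenable, and $\{y\}\in Y$ by \eqref{eq:kennedy}. Since $Y$ is closed, it contains $\{x\}$.
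\end{proof}

\section{The Furstenberg Boundary of the Isotropy}\label{sec:boundary}

We return to our standing assumptions. To build an ideal we need a representation of each isotropy group that is canonical, and hence compatible with conjugation, and that varies measurably. For $a\in C_c(\G)$ and $\Lambda\subseteq\Gamma$ in $\Sub(\G)$ put
\[
n_a(\Gamma,\Lambda)=\|\lambda_{\Gamma/\Lambda}[a]\|.
\]
Fix a countable set $\mathcal D\subseteq C_c(\G)$ that is dense in the inductive limit topology. The first part of the next lemma is a version of Fell's continuity of induction \cite{Fel}.

\begin{lemma}\label{lem:lsc}
The function $n_a$ is lower semicontinuous, and the amenable subgroups form a Borel subset of $\Sub(\G)$.
\end{lemma}
\begin{proof}
The representation $\lambda_{\Gamma/\Lambda}$ is induced from the trivial representation $1_\Lambda$. It therefore acts by convolution on the Hausdorff completion of $C_c(\Gamma)$ for the seminorm $1_\Lambda[b^**b]^{1/2}$. Every element of $C_c(\Gamma)$ extends to $\G$, so
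\[
n_a(\Gamma,\Lambda)^2=\sup\frac{1_\Lambda[b^**a^**a*b]}{1_\Lambda[b^**b]},
\]
where convolutions are taken in $\Gamma$ and $b\in C_c(\G)$ ranges over the functions with non-zero denominator. Numerator and denominator are continuous in $(\Gamma,\Lambda)$, by continuity of the Haar measures and modular functions. This proves the first claim. By Hulanicki's theorem, $\Lambda$ is amenable exactly if $n_a(\Lambda,\Lambda)\le n_a(\Lambda,\{p(\Lambda)\})$ for all $a\in\mathcal D$, which is a Borel condition.
\end{proof}

A closed subgroup of a locally compact group $\Gamma$ is \emph{relatively amenable} if it fixes a point in every non-empty compact convex $\Gamma$-space. Caprace--Monod \cite[Theorem~2]{CM} show that such subgroups are amenable whenever $\Gamma$ has a connected closed normal subgroup with discrete quotient. This applies to every Lie group.

Part (a) below adapts an argument of Le Boudec--Matte Bon \cite{LBMB} for discrete groups.

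\begin{proposition}\label{prop:lie}
Let $\Gamma$ be a second countable Lie group and $P$ the stabiliser of a point $z$ in its Furstenberg boundary $Z$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The group $P$ is amenable, and $\lambda_{\Gamma/P}\prec\lambda_{\Gamma/\Lambda}$ for every closed amenable $\Lambda\le\Gamma$.
\item If $\lambda_\Gamma\prec\lambda_{\Gamma/P}$, then $\Gamma$ is discrete and $C^*$-simple.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) The space $Z$ is minimal and strongly proximal, and it maps equivariantly into every non-empty compact convex $\Gamma$-space \cite{Gla}. So $P$ is relatively amenable, hence amenable. An amenable subgroup $\Lambda$ fixes a probability measure $m$ on $Z$. Choose a net with $g_im\to\delta_z$ such that $g_i\Lambda g_i^{-1}$ converges to some $\Lambda'$. Then $\Lambda'$ fixes $\delta_z$, so $\Lambda'\le P$. Lemma~\ref{lem:lsc} gives $\lambda_{\Gamma/\Lambda'}\prec\lambda_{\Gamma/\Lambda}$. Amenability of $P$ gives $1_P\prec\lambda_{P/\Lambda'}$, and inducing to $\Gamma$ yields $\lambda_{\Gamma/P}\prec\lambda_{\Gamma/\Lambda'}$.

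(b) If $\Gamma$ is discrete and not $C^*$-simple, its action on $Z$ is not topologically free \cite{KK}. For such a boundary action, $\lambda_\Gamma\not\prec\lambda_{\Gamma/P}$ by \cite[Proposition~3.5]{BKKO}.

Now let the identity component $S$ of $\Gamma$ be non-trivial. By (a), it suffices to find one closed amenable $\Lambda$ with $\lambda_\Gamma\not\prec\lambda_{\Gamma/\Lambda}$. Any non-trivial closed amenable normal subgroup will do, since it acts trivially in every representation weakly contained in $\lambda_{\Gamma/\Lambda}$. If there is none, then $S$ is semisimple, non-compact and has trivial centre. Take an Iwasawa decomposition $S=KAN$ and put $\Lambda=AN$. Every automorphism of $S$ maps $\Lambda$ to a conjugate, so the restriction of $\lambda_{\Gamma/\Lambda}$ to $S$ is a multiple of $\lambda_{S/\Lambda}$.

The compact group $K$ is transitive on $S/\Lambda$, so the $K$-invariant vectors of $\lambda_{S/\Lambda}$ form a line. Each $K$-bi-invariant function in $C_c(S)$ acts as a multiple of the projection onto that line. These functions form an infinite-dimensional space, so a non-zero one acts as zero. As $S$ is open, this function lies in $C_c(\Gamma)$, and it is annihilated by $\lambda_{\Gamma/\Lambda}$ but not by $\lambda_\Gamma$.
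\end{proof}

\section{Induction of Boundary Representations}\label{sec:induction}

In the \'etale case the isotropy can be reached by compressing with functions on $X$. In general this is not possible, and we let the isotropy act by multipliers instead. That requires a continuous family of groups, so we first pass to an extension of $X$ that is generically one-to-one. Let $\Omega$ be the set of continuity points of the map $X\to\Sub(\G)$, $y\mapsto\Gamma_y$.

\begin{lemma}\label{lem:omega}
The set $\Omega$ is an invariant dense $G_\delta$.
\end{lemma}
\begin{proof}
The continuity points of a map into a metrisable space form a $G_\delta$. The isotropy is closed in $\G$, so the map is continuous at $x$ exactly if each open set meeting $\Gamma_x$ also meets $\Gamma_y$ for all $y$ near $x$. For $O$ in a countable basis of relatively compact open sets, the set $\{y\mid\Gamma_y\cap\overline O\neq\emptyset\}$ is closed. Every point outside the boundaries of these sets lies in $\Omega$, so $\Omega$ is comeagre. Finally, let $s(g)\in\Omega$ and $y_n\to r(g)$. As $r$ is open, there are $g_n\to g$ with $r(g_n)=y_n$ for large $n$. Then $\Gamma_{y_n}=g_n\Gamma_{s(g_n)}g_n^{-1}\to\Gamma_{r(g)}$.
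\end{proof}

Let $\Xt$ be the closure of $\{\Gamma_y\mid y\in\Omega\}$ in $\Sub(\G)$. It is invariant, and its fibre over $y\in\Omega$ is the single point $\Gamma_y$. Form the transformation groupoid
\[
\Gt=\{(\Lambda,g)\in\Xt\times\G\mid p(\Lambda)=r(g)\},
\]
with range $\Lambda$, source $g^{-1}\Lambda g$, and Haar system lifted from $\G$. Since $p$ is proper, $C_c(\G)$ is a $*$-subalgebra of $C_c(\Gt)$. For $y\in\Omega$, the source fibre of $\Gt$ at $\Gamma_y$ is a copy of $\G_y$, with isotropy group $\Gamma_y$. So $\pi_y$ and $\Ind\sigma$, for a representation $\sigma$ of $\Gamma_y$, extend to representations $\tilde\pi_y$ and $\widetilde{\Ind}\,\sigma$ of $C^*(\Gt)$ on the same Hilbert spaces.

\begin{lemma}\label{lem:lift}
Let $x\in\Omega$ and let $\tilde\pi$ be a representation of $C^*(\Gt)$. If $\|\pi_x(f)\|\le\|\tilde\pi(f)\|$ for all $f\in C_c(\G)$, then $\|\tilde\pi_x(F)\|\le\|\tilde\pi(F)\|$ for all $F\in C_c(\Gt)$.
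\end{lemma}
\begin{proof}
By assumption $\pi_x$ is a representation of the $C^*$-subalgebra of $\tilde\pi(C^*(\Gt))$ generated by $\tilde\pi(C_c(\G))$. Extend it to the larger algebra as in \cite[2.10.2]{Dix}. This gives a non-degenerate representation $\rho\prec\tilde\pi$ of $C^*(\Gt)$ on a space containing $L^2(\G_x)$, with $\rho(f)\xi=\pi_x(f)\xi$ for $f\in C_c(\G)$ and $\xi\in L^2(\G_x)$.

Extend $\rho$ to the multipliers $C_0(\Xt)$ and then to bounded Borel functions on $\Xt$. As $\pi_x$ is non-degenerate, we have
\[
\rho(h\circ p)\xi=(h\circ r)\xi\qquad(\xi\in L^2(\G_x))
\]
for $h\in C_0(X)$, and therefore for all bounded Borel functions $h$ on $X$. The orbit $O=r(\G_x)$ is $\sigma$-compact, so this applies to $1_O$ and gives $\rho(1_{p^{-1}(O)})\xi=\xi$. Since $O\subseteq\Omega$, for $k\in C_0(\Xt)$ we have $k1_{p^{-1}(O)}=h\circ p$ with the Borel function $h(y)=1_O(y)k(\Gamma_y)$. Hence $\rho(k)\xi=\tilde\pi_x(k)\xi$. The products $kf$ span a subspace of $C_c(\Gt)$ that is dense in the inductive limit topology. So $\tilde\pi_x$ is a subrepresentation of $\rho$.
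\end{proof}

For $a\in C_c(\G)$ and $F\in C_c(\Gt)$ define $a\cdot F\in C_c(\Gt)$ by
\[
(a\cdot F)(\Lambda,g)=\int_\Lambda a(t)F(\Lambda,t^{-1}g)\,d\beta^\Lambda(t).
\]
For $g\in\G_y$, let $a^g\in C_c(\Gamma_y)$ be the function for which conjugation by $g$ carries the measure $a^g\beta^{\Gamma_y}$ to $a\beta^{\Gamma_{r(g)}}$. Thus $a^g(t)=\omega(g)\,a(gtg^{-1})$, where $\omega(g)>0$ compares the two Haar measures. The function $\omega$ is continuous on $\G_y$, because $g\mapsto g\Gamma_yg^{-1}$ is. So $g\mapsto\|\sigma[a^g]\|$ is continuous for every representation $\sigma$ of $\Gamma_y$. It is bounded by $\sup_\Lambda\int|a|\Delta_\Lambda^{-1/2}d\beta^\Lambda<\infty$.

\begin{lemma}\label{lem:multiplier}
Let $y\in\Omega$, $a\in C_c(\G)$ and $F\in C_c(\Gt)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every representation $\sigma$ of $\Gamma_y$,
\[
\|\widetilde{\Ind}\,\sigma(a\cdot F)\|\le\sup_{g\in\G_y}\|\sigma[a^g]\|\;\|\widetilde{\Ind}\,\sigma(F)\|.
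\]
\item We have $\tilde\pi_y(a\cdot F)=M\tilde\pi_y(F)$ for a bounded operator $M$ that does not depend on $F$ and satisfies $\|M\|\ge\|\lambda_{\Gamma_y}[a]\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Gamma=\Gamma_y$. Choose a Borel section $\tau\colon\G_y/\Gamma\to\G_y$ mapping compact sets to relatively compact sets, and identify $\G_y$ with $\G_y/\Gamma\times\Gamma$ by $(q,t)\mapsto\tau(q)t$. The measure $\mu_y$ is right $\Gamma$-invariant. By uniqueness of Haar measure it equals $\nu\times\check\beta$, where $\check\beta$ is the image of $\beta^\Gamma$ under inversion and $\nu$ has full support. For $\xi\in C_c(\G_y)$ put $\xi_q(t)=\xi(\tau(q)t)$. Then $\eta^**\xi=\int\eta_q^**\xi_q\,d\nu(q)$. So by \eqref{eq:induced} the map
\[
\xi\otimes v\longmapsto\big(q\mapsto\sigma[\xi_q]v\big)
\]
embeds the space of $\Ind\sigma$ isometrically into $L^2(\nu;H_\sigma)$.

Left invariance of the Haar system gives
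\[
((a\cdot F)*\xi)(g)=\int_{\Gamma_{r(g)}}a(t)\,(F*\xi)(t^{-1}g)\,d\beta^{\Gamma_{r(g)}}(t).
\]
Conjugating the variable $t$ by $\tau(q)$, we find $((a\cdot F)*\xi)_q=a^{\tau(q)}*(F*\xi)_q$. Hence $\widetilde{\Ind}\,\sigma(a\cdot F)$ is $\widetilde{\Ind}\,\sigma(F)$ followed by the decomposable operator with fibres $\sigma[a^{\tau(q)}]$, which proves (a).

For (b), the same formula holds on $L^2(\G_y)=L^2(\nu)\otimes L^2(\Gamma,\check\beta)$, with $M$ the decomposable operator whose fibres are the left convolutions by $a^{\tau(q)}$. These fibres are unitarily equivalent to $\lambda_\Gamma[a^{\tau(q)}]$. The norm $\|\lambda_\Gamma[a^g]\|$ is continuous in $g$ and depends only on $g\Gamma$. As $\nu$ has full support, its essential supremum is at least its value at $g=y$.
\end{proof}

We can now produce ideals. Small subgroups play no role in this step.

\begin{proposition}\label{prop:necessary}
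Suppose that every isotropy group of $\G$ is a Lie group. If $\G$ has the intersection property, then a generic isotropy group is discrete and $C^*$-simple.
\end{proposition}
\begin{proof}
For each $y$ choose $P_y\le\Gamma_y$ as in Proposition~\ref{prop:lie} and put $\sigma_y=\lambda_{\Gamma_y/P_y}$. Then $\sigma_y\prec\lambda_{\Gamma_y}$. For $a\in C_c(\G)$ define
\[
l_a(y)=\|\lambda_{\Gamma_y}[a]\|,\qquad
m_a(y)=\|\sigma_y[a]\|=\min\{n_a(\Gamma_y,\Lambda)\mid\Lambda\le\Gamma_y\text{ closed and amenable}\}.
\]
The last expression is preserved by isomorphisms of groups, so
\begin{equation}\label{eq:orbit}
m_a(r(g))=\|\sigma_y[a^g]\|\qquad(g\in\G_y).
\end{equation}

Assume that the conclusion fails. By Proposition~\ref{prop:lie}(b) there are $a\in\mathcal D$ and a rational $c>0$ such that
\[
E=\{y\in\Omega\mid m_a(y)<c<l_a(y)\}
\]
is not meagre. This set is the projection of the set of pairs $(y,\Lambda)\in\Omega\times\Sub(\G)$ for which $\Lambda\le\Gamma_y$ is amenable and $n_a(\Gamma_y,\Lambda)<c<n_a(\Gamma_y,\{y\})$. That set of pairs is Borel by Lemma~\ref{lem:lsc}. So $E$ is analytic and has the Baire property \cite[Theorem~21.6]{Kec}, and it is comeagre in some non-empty open set $V$. Pick $x\in E\cap V$ and $h\in C_c(V)$ with $0\le h\le1=h(x)$, and replace $a$ by $(h\circ r)a$. Now $l_a(x)>c$, while $m_a\le c$ on a comeagre subset of $X$.

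By Lemma~\ref{lem:KU}, applied to $r$ and to $s$, there is a comeagre set $\Omega'\subseteq\Omega$ such that for $y\in\Omega'$ the inequality $m_a(r(g))\le c$ holds for a dense set of $g\in\G_y$. By \eqref{eq:orbit} and continuity,
\[
\|\sigma_y[a^g]\|\le c\qquad\text{for all }y\in\Omega'\text{ and }g\in\G_y.
\]

Let $\pi=\bigoplus_{y\in\Omega'}\Ind\sigma_y$. It is a representation of $\Csr(\G)$, because $\Ind\sigma_y\prec\pi_y$. It is faithful on $C_0(X)$, because $\Omega'$ is dense. By the intersection property $\pi$ is faithful. So Lemma~\ref{lem:lift} applies to $x$ and $\tilde\pi=\bigoplus_{y\in\Omega'}\widetilde{\Ind}\,\sigma_y$. Together with Lemma~\ref{lem:multiplier} it gives
\[
\|M\tilde\pi_x(F)\|=\|\tilde\pi_x(a\cdot F)\|\le\|\tilde\pi(a\cdot F)\|\le c\,\|\tilde\pi(F)\|\qquad(F\in C_c(\Gt)),
\]
where $\|M\|\ge l_a(x)$. Letting $F$ run through a contractive approximate unit of $C^*(\Gt)$, we obtain $l_a(x)\le\|M\|\le c$. This is a contradiction.
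\end{proof}

\section{Simplicity of Groupoid $C^*$-algebras}\label{sec:simplicity}

We now assemble the previous sections.

\begin{theorem}\label{thm:main}
Let $\G$ be a second countable locally compact Hausdorff groupoid with a Haar system and without small subgroups. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\G$ has the intersection property.
\item For generic $x$, the group $\Gamma_x$ is discrete and $C^*$-simple.
\item For generic $x$, the group $\Gamma_x$ contains no recurrent amenable subgroup.
\end{enumerate}
\end{theorem}
\begin{proof}
The isotropy groups are Lie groups, so (i) implies (ii) by Proposition~\ref{prop:necessary}. By \eqref{eq:kennedy}, (ii) implies (iii).

Assume (iii). Then $X_{\mathrm d}$ is dense by Lemma~\ref{lem:nondiscrete}. If (i) fails, Lemma~\ref{lem:local} and Proposition~\ref{prop:chart}(b) give a chart $V$ whose \'etale groupoid $\Ge$ lacks the intersection property. By Proposition~\ref{prop:etale}, there is a non-empty open set $U\subseteq T$ whose generic points carry a recurrent amenable subgroup. By Lemma~\ref{lem:KU} and Proposition~\ref{prop:chart}(a), the same is true of the generic points of $\theta^{-1}(U)$. This contradicts (iii).
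\end{proof}

\begin{theorem}\label{thm:residual}
Let $\G$ be as in Theorem~\ref{thm:main}. Then $\G$ has the residual intersection property if and only if none of its isotropy groups contains a recurrent amenable subgroup.
\end{theorem}
\begin{proof}
For a closed invariant set $F$, the groupoid $\G|_F$ again satisfies the hypotheses, and a subgroup based in $F$ is recurrent in $\G|_F$ exactly if it is recurrent in $\G$. So if there are no recurrent amenable subgroups, Theorem~\ref{thm:main} shows that every $\G|_F$ has the intersection property.

Conversely, assume the residual intersection property and let $\Lambda\le\Gamma_x$ be closed and amenable. Restricting to the orbit closure, we may assume that the orbit of $x$ is dense. By Theorem~\ref{thm:main}, a generic isotropy group is discrete and $C^*$-simple. In particular the open invariant set $X_{\mathrm d}$ is non-empty, so it contains $x$. Choose a chart around $x$. In its \'etale groupoid $\Ge$ the orbit of $\theta(x)$ is dense, and a generic isotropy group is $C^*$-simple by Lemma~\ref{lem:KU}. Propositions~\ref{prop:notrecurrent} and~\ref{prop:chart}(a) show that $\Lambda$ is not recurrent.
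\end{proof}

For a minimal groupoid the two intersection properties coincide, and both mean simplicity.

\begin{corollary}\label{cor:simple}
For $\G$ as in Theorem~\ref{thm:main}, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Csr(\G)$ is simple.
\item $\G$ is minimal and has no recurrent amenable subgroups in the isotropy.
\item $\G$ is minimal and a generic isotropy group is discrete and $C^*$-simple.
\end{enumerate}
\end{corollary}

For group actions a single point suffices. When the group is countable and the space compact, the next statement is due to Ozawa \cite[Theorem~14]{Oza} in one direction, and to Bray--Kennedy \cite{BK} and Boldrini (see \cite{Bol}) in the other.

\begin{corollary}\label{cor:lie}
Let a second countable Lie group $L$ act minimally on a second countable locally compact Hausdorff space $X$. Then $C_0(X)\rtimes_{\mathrm r}L$ is simple if and only if some stabiliser is discrete and $C^*$-simple. In that case all stabilisers are discrete and a generic one is $C^*$-simple.
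\end{corollary}
\begin{proof}
The crossed product is the reduced $C^*$-algebra of the transformation groupoid, whose subgroups are the pairs $(y,\Lambda)$ with $\Lambda\le L_y$. If it is simple, Corollary~\ref{cor:simple} applies, and $X_{\mathrm d}=X$ by minimality.

Conversely, suppose that $L_x$ is discrete and $C^*$-simple. Let $Y$ be the closure of the conjugacy class of an amenable subgroup $(y,\Lambda)$. By minimality $Y$ contains a pair $(x,\Lambda')$, where $\Lambda'$ is a Chabauty limit of conjugates $\Lambda_n$ of $\Lambda$. In a non-empty compact convex $L$-space each $\Lambda_n$ fixes a point, and $\Lambda'$ fixes any cluster point of these points. So $\Lambda'$ is relatively amenable, hence amenable. By \eqref{eq:kennedy}, $Y$ contains the trivial subgroup at $x$, and therefore at every unit. Thus condition (ii) of Corollary~\ref{cor:simple} holds.
\end{proof}

\section{Two Counterexamples}\label{sec:examples}

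We first show that small subgroups have to be excluded, even when all isotropy groups are finite. Renault's notion of discretely trivial isotropy \cite{Ren91} rules out the same phenomenon.

\begin{proposition}\label{prop:small}
There is a minimal action of a second countable locally compact amenable group $L$ on a compact metrisable space $X$ such that the transformation groupoid has no recurrent subgroups, but $C(X)\rtimes_{\mathrm r}L$ is not simple.
\end{proposition}
\begin{proof}
Let $\zeta\in\mathbb T$ have infinite order and put
\[
X=\{(z,x)\in\mathbb T\times[-2,2]^{\Z}\mid |x_n|=|1-\zeta^nz|\text{ for all }n\}.
\]
The compact group $K=\{\pm1\}^{\Z}$ acts by changing the signs of the $x_n$. Together with the map $(z,(x_n))\mapsto(\zeta z,(x_{n+1}))$, this gives an action of $L=K\rtimes\Z$. It is minimal, since $X/K$ is the circle with an irrational rotation. If $z\notin\zeta^{\Z}$, the stabiliser is trivial. Otherwise it is generated by the sign change $e_n$ of the unique vanishing coordinate. By minimality, the closure of any conjugacy class of subgroups contains a subgroup based at a point with trivial stabiliser. It therefore contains all trivial subgroups, so no subgroup is recurrent.

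Induce the non-trivial character $\chi$ of a stabiliser $\langle e_0\rangle$ to the crossed product, which is reduced as $L$ is amenable. The restriction of this representation to $K$ is $\bigoplus_n\Ind_{\langle e_n\rangle}^K\chi$, which has no invariant vectors. So it annihilates the non-zero projection given by the indicator function of the compact open subgroup $K$.
\end{proof}

The second example rests on the fact that, in a groupoid, a limit of amenable subgroups need not be amenable, as observed in \cite{Bol}. With uncountably many bisections this can be made to happen at every unit at once.

For a group $Q$ let $F_Q$ be the free group on the set $Q$, on which $Q$ acts by translation. Let $F_Q^{(n)}$ be its $n$-th derived subgroup, with $F_Q^{(\infty)}=1$. For $n\in\{1,2,\dots,\infty\}$ put
\[
Q[n]=\big(F_Q/F_Q^{(n)}\big)\rtimes Q.
\]
This group is generated by $Q$ and one new element, the basis element indexed by the identity. Note that $Q[\infty]=Q*\Z$.

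Let $X$ be the Cantor set and $\mathfrak c$ the least ordinal of cardinality $2^{\aleph_0}$. List the points of $X$ as $(z_\alpha)_{\alpha<\mathfrak c}$, with each point occurring for an unbounded set of indices. Choose continuous functions $n_\alpha\colon X\to\{1,2,\dots,\infty\}$ taking the value $\infty$ exactly at $z_\alpha$. For $x\in X$ define
\[
Q_x^0=1,\qquad Q_x^{\alpha+1}=Q_x^\alpha[n_\alpha(x)],
\]
taking unions at limit ordinals, and put $Q_x=Q_x^{\mathfrak c}$. Let $t_\alpha(x)$ be the generator added at step $\alpha$. An element $w$ of the free group $\mathbb F$ on letters $(t_\alpha)_{\alpha<\mathfrak c}$ then has a value $w(x)\in Q_x$.

\begin{lemma}\label{lem:groups}
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $w\in\mathbb F$, the set $\{x\mid w(x)=1\}$ is clopen.
\item If $A\subseteq\mathfrak c$ is finite and $x\neq z_\alpha$ for all $\alpha\in A$, then the $t_\alpha(x)$ with $\alpha\in A$ generate a solvable group.
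\item Every $Q_x$ is $C^*$-simple.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We use transfinite induction on the largest index $\alpha$ occurring in $w$. Write $w=\big(\prod_ju_jt_\alpha^{\varepsilon_j}u_j^{-1}\big)u$, where $u$ and the $u_j$ involve only smaller indices. Then $w(x)=1$ exactly if $u(x)=1$ and the word $\prod_j[u_j(x)]^{\varepsilon_j}$ in the free group on $Q_x^\alpha$ lies in the $n_\alpha(x)$-th derived subgroup. By induction, the condition $u(x)=1$ and the pattern of equalities among the $u_j(x)$ are locally constant. So locally that word is a fixed element $v$ of a fixed free group of finite rank, which is a retract of the ambient one. The derived series of a free group has trivial intersection. Hence $v$ lies in the $n$-th term either for all $n\le\infty$ or for only finitely many finite $n$. In both cases this is a clopen condition on $n$.

(b) If $R\le Q$ is solvable and $n<\infty$, then $R$ and the new generator of $Q[n]$ lie in the solvable group $(F_Q/F_Q^{(n)})\rtimes R$. Now use induction on $|A|$.

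(c) For an unbounded set of $\alpha\geq1$ we have $Q_x^{\alpha+1}=Q_x^\alpha*\Z$ with $Q_x^\alpha$ infinite. Such free products are $C^*$-simple \cite{PS}, and $C^*$-simplicity passes to directed unions.
\end{proof}

\begin{theorem}\label{thm:uncountable}
There is a minimal Hausdorff \'etale groupoid $\G$ whose unit space is the Cantor set, all of whose isotropy groups are $C^*$-simple, and for which $\Csr(\G)$ is not simple.
\end{theorem}
\begin{proof}
Let $\phi$ be a minimal homeomorphism of $X$. Put $D=\bigoplus_{\Z}\mathbb F$ and let the wreath product $W=D\rtimes\Z$ act on $X$ through $\Z$. Let $N_x$ be the kernel of the surjection
\[
D\to L_x=\bigoplus_{k\in\Z}Q_{\phi^{-k}(x)},\qquad(w_k)_k\mapsto\big(w_k(\phi^{-k}(x))\big)_k.
\]
The shift carries $N_x$ to $N_{\phi(x)}$. By Lemma~\ref{lem:groups}(a), the set $\{(w,x)\mid w\in N_x\}$ is therefore a clopen normal subgroupoid of the transformation groupoid $W\ltimes X$. The quotient $\G$ is Hausdorff, \'etale and minimal. Since $\Z$ acts freely, the isotropy group at $x$ is $L_x$. It is $C^*$-simple by Lemma~\ref{lem:groups}(c), as $C^*$-simplicity passes to finite products and directed unions.

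Summation over the fibres of $\G\to\Z\ltimes X$ is a $*$-homomorphism $q\colon C_c(\G)\to C_c(\Z\ltimes X)$. For $f\in C_c(\G)$ put
\[
\varphi_x(f)=q(f)(0,x)=\sum_{\gamma\in L_x}f(\gamma),
\]
which is continuous in $x$. The support of $f$ is covered by the images of finitely many sets $\{w\}\times X$. By Lemma~\ref{lem:groups}(b), for all but finitely many $x$ the restriction of $f$ to $L_x$ is thus supported in a solvable subgroup. For these $x$,
\[
|\varphi_x(f)|\le\|\lambda_{L_x}(f|_{L_x})\|\le\|f\|_{\Csr(\G)}.
\]
By continuity, $|\varphi_x(f)|\le\|f\|_{\Csr(\G)}$ for every $x$. So each $\varphi_x$ extends to a state of $\Csr(\G)$.

Regard $t_0$ as an element of the summand of $D$ with index $0$, and let $u$ be the indicator function of the image of $\{t_0\}\times X$. Then $u\neq1$, because $t_0(x)\ne1$, but $q(1-u)=0$. Hence the state $\varphi_x$ vanishes on the non-zero ideal generated by $1-u$, and this ideal is proper.
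\end{proof}

\begin{remark}
By \eqref{eq:kennedy} and minimality, the closure of the conjugacy class of any amenable subgroup of this groupoid contains all trivial subgroups. So it has no recurrent amenable subgroup, and no confined amenable section in the sense of \cite{KKLRU}. Its orbits are infinite and its unit space is compact. A countability assumption is therefore needed in \cite[Theorem~6.5 and Corollary~6.6]{Bor} and in the Hausdorff case of \cite[Theorem~A]{KKLRU}.
\end{remark}

All groupoids considered here are Hausdorff, whereas holonomy groupoids of foliations often are not.

\begin{question}
Does Theorem~\ref{thm:main} extend to non-Hausdorff groupoids without small subgroups, with $\Csr(\G)$ replaced by a suitable essential quotient?
\end{question}

\begin{thebibliography}{99}
\bibitem{Bol} P. Boldrini, \emph{A characterization of simplicity of reduced groupoid $C^*$-algebras}, arXiv:2609.21553.
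\bibitem{Bor} C. Borys, \emph{The Furstenberg boundary of a groupoid}, arXiv:1904.10062.
\bibitem{BK} T. Bray and M. Kennedy, \emph{Simplicity of reduced crossed products}, arXiv:2608.17025.
\bibitem{BKKO} E. Breuillard, M. Kalantar, M. Kennedy and N. Ozawa, \emph{$C^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. IH\'ES \textbf{126} (2017), 35--71.
\bibitem{CM} P.-E. Caprace and N. Monod, \emph{Relative amenability}, Groups Geom. Dyn. \textbf{8} (2014), 747--774.
\bibitem{CN} J. Christensen and S. Neshveyev, \emph{Isotropy fibers of ideals in groupoid $C^*$-algebras}, Adv. Math. \textbf{447} (2024); arXiv:2308.10768.
\bibitem{Dix} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.
\bibitem{Fel} J. M. G. Fell, \emph{Weak containment and induced representations of groups. II}, Trans. Amer. Math. Soc. \textbf{110} (1964), 424--447.
\bibitem{Gla} S. Glasner, \emph{Proximal flows}, Lecture Notes in Math. 517, Springer, 1976.
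\bibitem{Haa} U. Haagerup, \emph{A new look at $C^*$-simplicity and the unique trace property of a group}, Operator algebras and applications, Abel Symp. 12, Springer, 2016.
\bibitem{IW} M. Ionescu and D. P. Williams, \emph{Irreducible representations of groupoid $C^*$-algebras}, Proc. Amer. Math. Soc. \textbf{137} (2009), 1323--1332.
\bibitem{KK} M. Kalantar and M. Kennedy, \emph{Boundaries of reduced $C^*$-algebras of discrete groups}, J. Reine Angew. Math. \textbf{727} (2017), 247--267.
\bibitem{Kaw} T. Kawabe, \emph{Uniformly recurrent subgroups and the ideal structure of reduced crossed products}, arXiv:1701.03413.
\bibitem{Kec} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.
\bibitem{Ken} M. Kennedy, \emph{An intrinsic characterization of $C^*$-simplicity}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020), 1105--1119.
\bibitem{KKLRU} M. Kennedy, S.-J. Kim, X. Li, S. Raum and D. Ursu, \emph{The ideal intersection property for essential groupoid $C^*$-algebras}, arXiv:2107.03980.
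\bibitem{LBMB} A. Le Boudec and N. Matte Bon, \emph{Subgroup dynamics and $C^*$-simplicity of groups of homeomorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018), 557--602.
\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.
\bibitem{Oza} N. Ozawa, \emph{Lecture on the Furstenberg boundary and $C^*$-simplicity}, lecture notes, 2014.
\bibitem{PS} W. L. Paschke and N. Salinas, \emph{$C^*$-algebras associated with free products of groups}, Pacific J. Math. \textbf{82} (1979), 211--221.
\bibitem{Rau} S. Raum, \emph{$C^*$-simplicity of locally compact Powers groups}, J. Reine Angew. Math. \textbf{748} (2019), 173--205.
\bibitem{Ren80} J. Renault, \emph{A groupoid approach to $C^*$-algebras}, Lecture Notes in Math. 793, Springer, 1980.
\bibitem{Ren91} J. Renault, \emph{The ideal structure of groupoid crossed product $C^*$-algebras}, J. Operator Theory \textbf{25} (1991), 3--36.
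\bibitem{SW} A. Sims and D. P. Williams, \emph{Renault's equivalence theorem for reduced groupoid $C^*$-algebras}, J. Operator Theory \textbf{68} (2012), 223--239.
\bibitem{Wil} D. P. Williams, \emph{A tool kit for groupoid $C^*$-algebras}, Math. Surveys Monogr. 241, Amer. Math. Soc., 2019.
\end{thebibliography}

\end{document}
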